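\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\Qb{\overline{\mathbb Q}}
\def\ep{\varepsilon}
\def\ba{{\bf a}}
\def\bm{{\bf m}}
\DeclareMathOperator{\lgcd}{lgcd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{On $\frac{x^n-1}{x-1}=y^q$, $\,px^2+z^{2n}=y^p$ and other\\ Diophantine equations of unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for almost all integers $x>1$, the Nagell--Ljunggren equation $(x^n-1)/(x-1)=y^q$ has no solution with $n>2$ and $q\ge2$. We also prove that, for every $\mu\ge2$, it has only finitely many solutions in which $x$ is a $\mu$-th power (Theorem 1.1). For fixed $n\ge 2$ and almost all $y$, the equation $px^2+z^{2n}=y^p$ has no coprime solution for any prime $p>3$ with $p\not\equiv7\pmod 8$ (Theorem 4.1). These results come from an effective decomposition theorem of Weil--Sprind\v zuk--Bombieri type for the curves $f(x)=y^q$, in which the constants depend on the number of terms of $f$ and not on its degree (Theorem 2.1). Another consequence is a version of Runge's theorem that is independent of the degree. The tools are Pad\'e-type approximation in several variables and Faltings' Product Theorem.
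\end{abstract}

\section{Introduction}

For a fixed polynomial $f$, the perfect powers among the values $f(x)$ are controlled by the theorems of Baker and of Schinzel and Tijdeman; see \cite{ST}. Much less is known when the degree of $f$ is itself an unknown. The equation $px^2+q^{2n}=y^p$ is an example. Laradji, Mignotte and Tzanakis \cite{LMT} reduced it to
\[
\pm q^n=\frac{\alpha^p+\bar\alpha^p}{\alpha+\bar\alpha}\,,\qquad \alpha=1+a\sqrt{-p}\,.
\]
For $p\equiv3\pmod 8$ the right-hand side is a reducible polynomial in $a$, and they settled this case using the primality of $q$. For $p\equiv1\pmod 4$ they restricted themselves to $p=5$. The recent work of Cazorla Garc\'ia, Koutsianas and Villagra-Torcomian \cite{CKV} on that case, and Lombardo's solution \cite{Lo} of $x^2-D=y^n$ for $D=2,3,5$, also concern one polynomial at a time.

The displayed equation is a quadratic analogue of the basic problem of this kind, the Nagell--Ljunggren equation
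\begin{equation}\label{NL}
\frac{x^n-1}{x-1}=y^q\,,\qquad x>1,\ y>1,\ n>2,\ q\ge2\,.
\end{equation}
Its only solutions are conjectured to be
\[
(x,y,n,q)=(3,11,5,2),\quad(7,20,4,2),\quad(18,7,3,3)\,.
\]
Nagell and Ljunggren showed that there are no others with $q=2$, $3\mid n$ or $4\mid n$. Shorey and Tijdeman proved that the solutions with a given $x$ are effectively bounded. We refer to \cite{BM} for these results. Bugeaud, Mignotte and Roy \cite{BMR} proved that, in any further solution with $q$ prime, $x$ has a prime factor $\equiv1\pmod q$. Bennett and Levin \cite{BL} proved that $n$ has at most three prime factors.

There is no solution in which $x$ is a square \cite{BMRS,Be}, and there are finitely many in which $x$ is a cube \cite{HKM}. For $x=z^\mu$ with a fixed prime $\mu\ge5$, Hirata-Kohno and Shorey \cite{HS} obtained finiteness when the prime $q$ exceeds $2(\mu-1)(2\mu-3)$. As far as we know, it was not known that (\ref{NL}) is insoluble for most bases $x$. We prove this, and we remove the restriction on $q$.

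\begin{theorem}\label{th NL}
\emph{(i)} The set of integers $x$ for which (\ref{NL}) has a solution $(y,n,q)$ has natural density zero.

\emph{(ii)} For every $\mu\ge2$, equation (\ref{NL}) has only finitely many solutions $(x,y,n,q)$ in which $x$ is a $\mu$-th power. They are effectively bounded in terms of $\mu$.

\emph{(iii)} If (\ref{NL}) has two solutions with the same $x$ and the same $q$, then $x$ is bounded by an effective absolute constant.
\end{theorem}

The reason for (i) is that a solution with $q$ prime forces $x$ to have a divisor close to $x^{1/q}$, however large $n$ is. The same holds for every polynomial with few terms.

\begin{theorem}\label{th gcd}
Let $k\ge1$, let $q$ be a prime and let $\ep>0$. There is an effective constant $C=C(k,q,\ep)$ with the following property. Suppose that $f\in\Z[X]$ is not a $q$-th power, that $f(0)=1$, and that $f$ has at most $k$ other terms, with coefficients at most $H$ in absolute value, where $H\ge2$. Then every integer solution of $f(x)=y^q$ with $|x|\ge(qH)^C$ satisfies
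\[
|x|^{1/q-\ep}\le\gcd(x,y-1)\le|x|^{1/q+\ep}\,.
\]
\end{theorem}

With a constant that depends on the degree of $f$, this is an instance of Weil's decomposition theorem in the form given by Sprind\v zuk \cite{Sp} and Bombieri \cite{Bo}. Abouzaid \cite{Ab} gave an explicit version in terms of greatest common divisors; see also Habegger \cite{Ha}. Those results apply to general curves, but they say nothing about (\ref{NL}) when $n$ is large compared with $x$. What is new in Theorem \ref{th gcd} is that the degree does not appear.

\medskip
{\em Remark}. We do not prove that (\ref{NL}) has finitely many solutions, and we give no rate of decay in Theorem \ref{th NL}(i). Our constants are computable, but we have not computed them.

\medskip
Theorem \ref{th gcd} is a special case of Theorem \ref{th main}. That theorem is stated in Section 2, together with its consequences for the theorems of Runge and Hilbert. Section 3 deduces Theorem \ref{th NL}. Section 4 treats the equation of \cite{LMT} with $p$ variable and with an arbitrary integer in place of the prime $q$. Theorem \ref{th main} is proved in Section 5.

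Several ideas of that proof have precedents. Pad\'e approximation to binomial functions at the primes dividing a base is the method of Beukers \cite{Beu}, which is also used in \cite{LMT}. Sorting the exponents of a lacunary expression by size, and expanding its root around the part with the smaller exponents, appears in the work of Zannier \cite{Za} and of Corvaja and Zannier \cite{CZ}. Amoroso, Masser and Zannier \cite{AMZ} used Thue's method to obtain height bounds independent of the exponents, for equations such as $t^n+(1-t)^n+(1+t)^n=1$.

\section{The equation $f(x)=y^q$ when $f$ is lacunary}

For a place $v$ of a number field $K$, let $|\cdot|_v$ extend the usual absolute value on $\Q_v$, and put $d_v=[K_v:\Q_v]/[K:\Q]$. The height of $\alpha\in K$ is $h(\alpha)=\sum_vd_v\log^+|\alpha|_v$. For a nonzero polynomial or vector $P$, let $|P|_v$ be the largest absolute value of a coefficient, and put $h(P)=\sum_vd_v\log|P|_v$. For $\alpha\ne0$ put
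\[
\lgcd(\alpha,\beta)=\sum_vd_v\log^+\frac1{\max(|\alpha|_v,|\beta|_v)}\,.
\]
These quantities do not depend on $K$. For rational integers, $\lgcd$ is the logarithm of the greatest common divisor.

Let $q$ be a prime and $H\ge2$. We say that $R\in\Qb[T]$ has {\em type} $(k,H,q)$ if
\[
R=\prod_jf_j^{e_j}\,,\qquad 0\le e_j<q\,,\qquad f_j(0)=1\,,
\]
where the polynomials $f_j$ have altogether at most $k$ non-constant terms, and each of their coefficients has height at most $\log H$. Everything in this paper is deduced from the next statement.

\begin{theorem}\label{th main}
Let $R$ have type $(k,H,q)$, and suppose that it is not a $q$-th power in $\Qb[T]$. Let $t,\gamma$ be algebraic numbers with $R(t)=\gamma^q$, and let $0<\ep\le1$.

\emph{(i)} If $A$ is an integer with $2\le A\le q$, and $h(t)\ge C_1(k,A,\ep)\log(qH)$, then
\[
\lgcd(t,\gamma-1)\le\Big(\frac1A+\ep\Big)h(t)\,.
\]

\emph{(ii)} If $h(t)\ge C_2(k,q,\ep)\log(qH)$, then
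\[
\Big|\lgcd(t,\gamma-1)-\frac1q\,h(t)\Big|\le\ep\,h(t)\,.
\]
The constants $C_1,C_2$ are effective and depend only on the indicated parameters.
\end{theorem}

A polynomial in $\Q[T]$ with constant term $1$ that is a $q$-th power over $\Qb$ is one over $\Q$. Hence (ii) contains Theorem \ref{th gcd}. Part (i) is uniform in $q$, and it gives the following form of Runge's theorem.

\begin{corollary}\label{cor Runge}
Let $g_1,g_2,\ldots\in\Z[X]$ be finitely many monic polynomials, with altogether at most $k$ non-leading terms and with coefficients at most $H$ in absolute value, where $H\ge2$. Let $\Gamma$ be the subgroup of $\Q(X)^*$ that they generate, let $q$ be a prime, and let $x\in\Z$. Each of the following conditions implies $|x|\le(qH)^{C(k)}$, with $C(k)$ effective.

\emph{(a)} Some $F\in\Gamma$ has degree divisible by $q$ and is not a $q$-th power in $\Q(X)$, but $F(x)$ is a $q$-th power in $\Q$.

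\emph{(b)} Some $F_1,F_2\in\Gamma$ are independent in $\Q(X)^*/\Q(X)^{*q}$, but $F_1(x)$ and $F_2(x)$ are both $q$-th powers in $\Q$.
\end{corollary}

\begin{proof}
Assume (a), and suppose that $|x|>(qH)^C$ with $C$ large in terms of $k$. We may take $F=\prod g_j^{e_j}$ with $0\le e_j<q$. Put $f_j(T)=T^{\deg g_j}g_j(1/T)$, $R=\prod f_j^{e_j}$ and $t=1/x$. Since $q\mid\deg F$, the polynomial $R$ is not a $q$-th power, while $R(t)$ is a $q$-th power in $\Q$.

We have $|f_j(t)-1|\le kH/|x|$. So the positive $q$-th root $\gamma$ of $R(t)$ is rational and satisfies $|\gamma-1|\le c(k)H/|x|$. Thus $\lgcd(t,\gamma-1)\ge\log|x|-\log(c(k)H)$. This contradicts Theorem \ref{th main}(i) with $A=2$ and $\ep=1/4$.

Under (b), choose $(a,b)\not\equiv(0,0)\pmod q$ such that $q$ divides $a\deg F_1+b\deg F_2$, and apply (a) to $F_1^aF_2^b$.
\end{proof}

The passage from (a) to (b) is the device of Bennett and Levin \cite{BL}. For two repunits of lengths $r<s$, their bound for $|x|$ has the order $q^{r-1+(s-r)/(q-1)}$.

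For the density statements we need two known facts.

\begin{lemma}\label{lem density}
Let $q$ be a prime. A set $\mathcal E$ of positive integers has density zero in each of the following cases.

\emph{(a)} For every $\ep>0$, all sufficiently large $x\in\mathcal E$ have a divisor in the interval $[x^{1/q-\ep},x^{1/q+\ep}]$.

\emph{(b)} There is an integer $c$, not a $q$-th power, that is congruent to a $q$-th power modulo every $x\in\mathcal E$.
\end{lemma}

\begin{proof}
(a) By Ford \cite[Theorem 1]{Fo}, the number of integers up to $X$ with a divisor in $(Y,Y^{1+u}]$ is $O(u^{0.086}X)$, provided that $100\le Y\le\sqrt X$ and $2Y\le Y^{1+u}\le Y^2$. For large $X$, every element of $\mathcal E\cap(X/2,X]$ has a divisor in $(X^{1/q-2\ep},X^{1/q+\ep}]$. Hence there are $O_q(\ep^{0.086}X)$ such elements, and $\ep$ is arbitrarily small.

(b) The polynomial $X^q-c$ is irreducible. By Chebotarev's theorem it has no root modulo the primes of a set of positive density. No element of $\mathcal E$ is divisible by any of these primes.
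\end{proof}

It follows that almost every integer is a good specialization, in the sense of Hilbert's irreducibility theorem, for infinitely many curves at once.

\begin{corollary}
Fix $k$, $H$ and a prime $q$. Almost all positive integers $x$ have the following property. For every $f\in\Z[X]$ with $f(0)\ne0$, with at most $k$ terms and with coefficients at most $H$ in absolute value, $f(x)$ is a $q$-th power only if $f$ is a $q$-th power.
\end{corollary}

\begin{proof}
There are finitely many possible values of $c=f(0)$. If $c$ is not a $q$-th power, use Lemma \ref{lem density}(b). Otherwise apply Theorem \ref{th main}(ii) to $R=f/c$ and $t=x$. For rational $\gamma$, the number $\lgcd(x,\gamma-1)$ is the logarithm of a divisor of $x$, so Lemma \ref{lem density}(a) applies.
\end{proof}

\section{The equation $(x^n-1)/(x-1)=y^q$}

Here we prove Theorem \ref{th NL}. We may assume that $q$ is prime. We first recall how linear forms in logarithms bound $q$.

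\begin{lemma}\label{lem q}
Every solution of (\ref{NL}) satisfies $q\ll(\log x)^3$, with an effective absolute constant.
\end{lemma}

\begin{proof}
Write $n=qm+r$ with $0\le r<q$. Then
\[
0<L:=q\log\frac{x^m}y+r\log x-\log(x-1)=\log\frac{x^n}{x^n-1}<2x^{-n}\,.
\]
The number $\frac nq\log x$ is at least $\log2$ and at least $h(x^m/y)$. By \cite{BW}, a nonzero linear form $L$ in the logarithms of three positive rationals $\alpha_i$, with integer coefficients at most $q$ in absolute value, satisfies $-\log|L|\ll\log q\prod\max(1,h(\alpha_i))$. Hence
\[
n\log x\ll(\log q)(\log x)^2\,\frac nq\log x\,,
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th NL}(i)]
Put
\[
R=(1-T^n)(1-T)^{q-1}\,,\qquad t=x\,,\qquad\gamma=(1-x)y\,.
\]
The polynomial $R$ has type $(2,2,q)$ and has simple roots. We have $R(t)=\gamma^q$ and $\lgcd(t,\gamma-1)=\log\gcd(x,y-1)$. Fix an integer $A\ge100$.

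{\em The exponents $q<A$}. For each such $q$, Theorem \ref{th main}(ii) and Lemma \ref{lem density}(a) show that the corresponding $x$ form a set of density zero.

{\em The exponents $q\ge A$}. Let $X$ be large in terms of $A$, let $X/2<x\le X$, and put $Y=X^{2/A}$. By Lemma \ref{lem q} we have $q\le\sqrt Y$, and Theorem \ref{th main}(i) applies with $\ep=1/A$. It gives $\gcd(x,y-1)\le Y$. Since $y^q\equiv1\pmod x$, every prime $\ell>Y$ that divides $x$ satisfies $\ell\equiv1\pmod q$.

We count these $x$; the implied constants are absolute. Let $x_0$ be the largest divisor of $x$ composed of primes $\le Y$. Since
\[
\sum_{x\le X}\log x_0\le X\sum_{\ell\le Y}\frac{\log\ell}{\ell-1}\ll\frac{X\log X}A\,,
\]
only $O(X/\sqrt A)$ integers $x\le X$ have $x_0>X^{1/\sqrt A}$. Among the others, the number for which $x/x_0$ is a prime power is
\[
\ll\sum_{x_0\le X^{1/\sqrt A}}\frac X{x_0\log X}\ll\frac X{\sqrt A}\,.
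\]
Every remaining $x$ has two distinct prime factors larger than $Y$, both $\equiv1\pmod q$. By the Brun--Titchmarsh inequality, the number of such $x$ is at most
\[
X\sum_{A\le q\le\sqrt Y}\Bigg(\sum_{\substack{Y<\ell\le X\\ \ell\equiv1\ (q)}}\frac1\ell\Bigg)^2\ll X\sum_{q\ge A}\frac{(\log A)^2}{q^2}\ll\frac X{\sqrt A}\,.
\]
The set in the theorem therefore has upper density $O(1/\sqrt A)$, and $A$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th NL}(ii)]
Let $x=z^\mu$ with $z>1$; we may assume that $\mu$ is prime. By the theorem of Shorey and Tijdeman quoted in the Introduction, it suffices to bound $x$. By that of Nagell and Ljunggren, $q\ge3$ and $4\nmid n$. So the largest prime factor $p$ of $n$ is odd.

Let $\Phi_d$ be the $d$-th cyclotomic polynomial, and suppose that $p^i\mid n$ with $i\ge1$. If a prime $\ell\ne p$ divides $\Phi_{p^i}(x)$, then $x$ has order $p^i$ modulo $\ell$. Hence $\ell>p$ and $\ell\nmid n(x-1)$, so $\ell$ divides $\Phi_{p^i}(x)$ and $y^q$ to the same power. Therefore, for some integer $y_i$,
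\begin{equation}\label{cyclo}
\Phi_{p^i}(x)=\begin{cases}p\,y_i^q&\text{if }x\equiv1\pmod p,\\ y_i^q&\text{otherwise.}\end{cases}
\end{equation}
If $p\le\mu$, then (\ref{cyclo}) with $i=1$ is one of finitely many equations $f(x)=cy_1^q$ in which $f$ has at least two simple roots, $y_1>1$ and $q\ge3$. The theorems of Schinzel--Tijdeman and Baker \cite[Chapters 10 and 6]{ST} bound $x$ effectively. Assume now that $p>\mu$.

Suppose first that $x\not\equiv1\pmod p$. Then $\Phi_p(z)\Phi_{p\mu}(z)=\Phi_p(z^\mu)=y_1^q$. A prime $\ell$ dividing $\Phi_p(z)$ exceeds $p$, and hence $\mu$. It does not divide $\Phi_{p\mu}(z)$, because this number divides $\Phi_\mu(z^p)\equiv\mu\pmod\ell$. So $F_1=\Phi_p(X)$ and $F_2=\Phi_p(X^\mu)$ both take $q$-th power values at $z$.

Suppose next that $x\equiv1\pmod p$. Then $p$ divides $n$ and $y^q$ to the same power, so $p^3\mid n$. By (\ref{cyclo}), $F_1=\Phi_{p^2}/\Phi_p$ and $F_2=\Phi_{p^3}/\Phi_p$ both take $q$-th power values at $x$.

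In either case $F_1$ and $F_2$ lie in a group generated by four binomials $X^d-1$. They are independent modulo $q$-th powers: $F_1$ has a simple zero, and $F_2$ has a simple zero at which $F_1$ is finite and nonzero. Corollary \ref{cor Runge}(b) gives $z\le(2q)^{C(4)}$. As $q\ll(\mu\log z)^3$ by Lemma \ref{lem q}, this bounds $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th NL}(iii)]
For $n_1<n_2$ the polynomials $(X^{n_i}-1)/(X-1)$ are independent modulo $q$-th powers, for the same reason. Hence $x\le(2q)^{C(3)}$, and Lemma \ref{lem q} bounds $x$.
\end{proof}

\section{The equation $px^2+z^{2n}=y^p$}

For fixed $n\ge2$ and fixed $p\ge5$ this equation has finitely many coprime solutions, by Darmon and Granville \cite{DG}. Their theorem gives no control as $p$ varies. Ours does.

\begin{theorem}\label{th LMT}
Fix $n\ge2$. Let $\mathcal E$ be the set of positive integers $y$ for which
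\[
px^2+z^{2n}=y^p\,,\qquad\gcd(x,y)=1
\]
holds with some positive integers $x,z$ and some prime $p>3$, $p\not\equiv7\pmod8$. Then $\mathcal E$ has density zero.
\end{theorem}

\begin{proof}
We may assume that $n=q$ is prime. We begin with the factorization used in \cite[Proposition 2.1]{LMT}. The hypotheses imply that $y$ is prime to $2pz$. The class number of $\Q(\sqrt{-p})$ is less than $p$, and its units are $\pm1$. Hence
\[
z^q+x\sqrt{-p}=\alpha^p\,,\qquad\alpha\bar\alpha=y\,,
\]
with coprime algebraic integers $\alpha,\bar\alpha$. If $p\equiv3\pmod8$, the residue field at $2$ has four elements and $\alpha^p\equiv1\pmod2$. Since $3\nmid p$, we get $\alpha\equiv1\pmod2$. So in all cases $\alpha=b+a\sqrt{-p}$ with $a,b\in\Z$.

The binomial theorem gives $z^q=bF$ with $F\equiv\pm p(pa^2)^{(p-1)/2}\pmod b$. A common prime factor of $b$ and $pa$ would divide both $y$ and $z$. Thus $\gcd(b,F)=1$, and $b=\pm w^q$ with $w\mid z$. Put $c=\pm2^{p-1}$, with the same sign, and $t=\bar\alpha/\alpha$. From $1+t=2b/\alpha$ and $1+t^p=2z^q/\alpha^p$ we obtain
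\begin{equation}\label{twist}
\Big(\frac z{w^p}\Big)^q=c\,\frac{1+t^p}{(1+t)^p}\,.
\end{equation}
Also $2z^q\equiv(2b)^p$ modulo both $\alpha$ and $\bar\alpha$, so $z^q\equiv cw^{pq}\pmod y$.

Suppose that $c$ is not a $q$-th power. Then one of the numbers $\pm2^j$ with $0\le j<q$ is a $q$-th power modulo $y$ but not in $\Z$. These $y$ have density zero by Lemma \ref{lem density}(b).

Suppose that $c$ is a $q$-th power. Choose $0\le e<q$ with $e\equiv-p\pmod q$, and put $R=(1+T^p)(1+T)^e$. This polynomial has type $(2,2,q)$ and has simple roots. By (\ref{twist}), $R(t)=\gamma^q$ for some $\gamma\in\Q(\sqrt{-p})$. Since $|t|=1$, we have $h(t)=\frac12\log y$ and $\lgcd(t,\gamma-1)=\frac12\log N\mathfrak d$, where $\mathfrak d$ is an ideal dividing $\bar\alpha$. By Theorem \ref{th main}(ii), the divisor $N\mathfrak d$ of $y$ lies in $[y^{1/q-\ep},y^{1/q+\ep}]$ once $y$ is large in terms of $q$ and $\ep$. Lemma \ref{lem density}(a) completes the proof.
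\end{proof}

\section{The equation $R(t)=\gamma^q$ in algebraic numbers}

This section contains the proof of Theorem \ref{th main}. The usual argument constructs a function on the curve with a zero of high order at the point $(0,1)$. It then differentiates this function until the value at $(t,\gamma)$ is nonzero. Each differentiation can add about $h(t)\deg R$ to the height, which is why the classical constants depend on the degree.

We shall instead write $R$ as a product of factors in separate groups of variables, one group for each order of magnitude among the exponents. A derivative with respect to a variable that stands for $t^m$ then adds only $O(m\,h(t))$ to the height. Three lemmas are needed. The first is a familiar gap principle; compare \cite{Le}.

\begin{lemma}\label{lem gap}
Let $t\ne0$ be a root of a nonzero $G\in\Qb[T]$ with $m$ terms. If the two largest exponents of $G$ differ by at least $L$, then $L\,h(t)\le h(G)+\log m$.
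\end{lemma}

\begin{proof}
Take $G$ monic. At each place we have $L\log^+|t|_v\le\log|G|_v$, with $\log m$ added on the right if $v$ is infinite. Sum over $v$.
\end{proof}

The second lemma sorts the exponents. For an integer vector, $|\cdot|$ denotes the sum of the absolute values of the entries.

\begin{lemma}\label{lem scales}
Let $k\ge1$, and let $\Omega$ be a computable function from positive integers to positive integers. There is a computable $N_0$ with the following property. For any positive integers $n_1,\ldots,n_k$, there exist positive integers $\Lambda,N$ with $\max(\Lambda,\Omega(\Lambda))\le N\le N_0$, a partition $I_1,\ldots,I_s$ of $\{1,\ldots,k\}$, positive integers $M_b$, and integer vectors $\bm_b$ with at most $\#I_b$ entries $(1\le b\le s)$, such that:

\emph{(a)} the entries of $\bm_b$ lie in $[M_b,\Lambda M_b]$;

\emph{(b)} for $i\in I_b$ we have $n_i=\ba_i\cdot\bm_b+n_i'$, where $\ba_i$ has non-negative integer entries, $1\le|\ba_i|\le\Lambda$ and $|n_i'|\le M_b/N^2$;

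\emph{(c)} $M_{b+1}\ge N^2M_b$ for $b<s$;

\emph{(d)} $|{\bf c}\cdot\bm_b|\ge M_b/N$ for every integer vector ${\bf c}$ with $0<|{\bf c}|\le\Omega(\Lambda)$.
\end{lemma}

\begin{proof}
Suppose that no $N_0$ works. Take a sequence of tuples $(n_i)$ whose $\nu$-th member admits no such data with $N\le\nu$. After passing to a subsequence, each $n_i$ is constant or tends to infinity, and each ratio $n_i/n_j$ has a limit in $[0,\infty]$. Put $i$ and $j$ in the same class when this limit is finite and nonzero. Number the classes $I_1,\ldots,I_s$ by increasing size of the $n_i$.

If the $n_i$ of the class $I_b$ are constant, take $M_b=1$, $\bm_b=(1)$ and $\ba_i=(n_i)$.

Otherwise fix one exponent $n_*$ of the class, and put $x_i=\lim n_i/n_*$ for $i\in I_b$. Let $E\subset\mathbb R$ be the $\Q$-span of the $x_i$. The inclusion $\iota:E\to\mathbb R$ lies in the open cone of $\Q$-linear maps $E\to\mathbb R$ that are positive at every $x_i$. Hence $\iota=\sum y_l\varphi_l$ with all $y_l>0$, for some basis $(\varphi_l)$ of $\mathrm{Hom}(E,\Q)$ contained in that cone. After scaling, the vectors $\ba_i=(\varphi_l(x_i))_l$ have positive integer entries, and $x_i=\ba_i\cdot(y_l)_l$. There are $\dim E$ numbers $y_l$ and their span contains $E$, so they are linearly independent over $\Q$. Put $\bm_b=(\lceil y_ln_*\rceil)_l$, and let $M_b$ be its least entry.

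Along the sequence, $n_i'/M_b\to0$ and $M_b/M_{b+1}\to0$. Moreover $\bm_b/M_b$ tends to a vector with $\Q$-independent entries. We can therefore fix first $\Lambda$ and then $N\ge\max(\Lambda,\Omega(\Lambda))$ so that (a)--(d) hold for all large $\nu$. This is a contradiction.

For a given $N_0$ there are finitely many choices of $\Lambda$, $N$, the partition and the $\ba_i$. For each choice, the conditions are linear in the integers $n_i$, $M_b$ and $\bm_b$. So the assertion that $N_0$ works is a sentence of Presburger arithmetic, which is decidable. Testing $N_0=1,2,\ldots$ finds a suitable value.
\end{proof}

The third lemma is the form of Faltings' Product Theorem that we use.

\begin{lemma}\label{lem product}
Let $U_1,\ldots,U_s$ be groups of variables, with at most $k$ variables in all, and let $0<\rho\le1$. There is an effective $c=c(k,\rho)$ with the following property. Let $D_1,\ldots,D_s$ be positive integers with $D_b\ge cD_{b+1}$ for $b<s$ and $D_s\ge c$. Let $\Delta\in\Qb[U_1,\ldots,U_s]$ be nonzero, of degree at most $D_b$ in $U_b$. Suppose that its Taylor expansion at an algebraic point $(u_1,\ldots,u_s)$ involves only exponents $(\nu_1,\ldots,\nu_s)$ with $\sum|\nu_b|/D_b>\rho$. Then, for some $b$, there is a nonzero $Q\in\Qb[U_b]$ with
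\[
Q(u_b)=0\,,\qquad\deg Q\le c\,,\qquad D_b\,h(Q)\le c\,(D_1+h(\Delta))\,.
\]
\end{lemma}

\begin{proof}
Homogenize $\Delta$ in each group. For $s\ge2$, Evertse's explicit Product Theorem \cite[Corollary to Theorems 1 and 2]{Ev} shows that the point lies in a proper product subvariety $V_1\times\cdots\times V_s$ with
\[
\deg V_b\le c'\,,\qquad D_b\,h(V_b)\le c'(D_1+\cdots+D_s+h(\Delta))\,.
\]
Here $c'=c'(k,\rho)$ is effective and $h(V_b)$ is the Faltings height. For $s=1$, add a factor $\mathbb P^1$ with degree $1$, and choose in it a point whose height is too large to satisfy these bounds. The proper factor must then be $V_1$.

Take $b$ such that $V_b$ is proper. The Chow form of $V_b$ has height $h(V_b)+O_k(\deg V_b)$; see \cite[\S4.3]{BGS}. Substitute into it the products of generic skew-symmetric matrices with the vector of coordinates. The coefficients of the result are forms that define $V_b$, of degree $O_k(\deg V_b)$ and height at most $h(V_b)+O_k(\deg V_b)$. Dehomogenize a nonzero one to obtain $Q$.
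\end{proof}

\begin{proof}[Proof of Theorem \ref{th main}(i)]
We may assume that the $f_j$ are non-constant and have exactly $k$ non-constant terms $c_iT^{n_i}$ in all. Let $K$ be a number field containing $t$, $\gamma$ and the $c_i$. Apply Lemma \ref{lem scales} to the $n_i$, and put
\[
h_0=h(t)\,,\qquad\delta=N^{-2}\,.
\]

All constants implied by $O(\cdot)$ below are effective and depend only on $k,A,\ep,\Lambda$. In particular they do not depend on $N$ or on $\Omega$. At finitely many points we shall need $N$, or $\Omega(\Lambda)$, to exceed such a constant. We define $\Omega(\Lambda)$ to be an integer exceeding all of these. This determines $N_0$ in terms of $k,A,\ep$, and we take $C_1=N_0^2$. Thus
\begin{equation}\label{small}
1\le\log(qH)\le\delta h_0\,.
\end{equation}
Since $N$ is large, (\ref{small}) and Lemma \ref{lem gap} with $L=1$ give:
\begin{quote}
$(*)$ A polynomial with $O(1)$ terms, whose coefficients have height $O(\log qH)$, vanishes at $t$ only if it is zero.
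\end{quote}
The argument has five steps.

\medskip\noindent
{\em Step 1: Separation of the variables.}
Let $f_{j,b}$ be the sum of $1$ and of those terms $c_iT^{n_i}$ of $f_j$ for which $i\in I_1\cup\cdots\cup I_b$. Thus $f_{j,0}=1$ and $f_{j,s}=f_j$. By $(*)$ we have $f_{j,b}(t)\ne0$; in particular $\gamma\ne0$.

Let $U_b$ be a group of variables, one for each entry of $\bm_b$, and let $U=(U_1,\ldots,U_s)$. Let $I_{jb}$ be the set of $i\in I_b$ whose term belongs to $f_j$. Define
\[
\psi_{jb}(T;U_b)=1+\sum_{i\in I_{jb}}\kappa_i(T)\,U_b^{\ba_i}\,,\qquad
\kappa_i(T)=\frac{c_iT^{n_i'}}{f_{j,b-1}(T)}\,.
\]
Write $T^{\bm_b}$ for the vector of powers of $T$ whose exponents are the entries of $\bm_b$. Then $\psi_{jb}(T;T^{\bm_b})=f_{j,b}/f_{j,b-1}$. So the substitution $U_b=T^{\bm_b}$ turns
\[
\Psi(T;U)=\prod_{j,b}\psi_{jb}(T;U_b)^{e_j}
\]
into $R(T)$. Let $W(T;U)$ be the power series in $U$ with constant term $1$ and $q$-th power $\Psi(T;U)$. By (\ref{small}) and Lemma \ref{lem scales}(a)--(c),
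\begin{equation}\label{kappa}
h(\kappa_i(t))=O(\delta M_bh_0)\qquad(i\in I_b)\,.
\end{equation}

\begin{quote}
{\em First Claim}: $\Psi(t;U)$ is not a $q$-th power in $\Qb[U]$.
\end{quote}
Proof: Put $d=k\Lambda$. The product $\Pi=\prod\psi_{jb}$ has degree at most $d$ in $U$ and constant term $1$. If $\mathcal E$ is the Euler operator in $U$, then $q\Pi\,\mathcal EW=GW$, where $G$ has degree at most $d$ and no constant term. So each homogeneous component $W_m$ with $m>0$ is a linear combination, with polynomial coefficients, of the preceding $d$ components.

Suppose that $\Psi(t;U)$ is a $q$-th power. Then $W(t;U)$ is a polynomial of degree at most $d$, so the coefficients of $W_m(T;U)$ for $d<m\le2d$ vanish at $T=t$. These coefficients are polynomials of degree at most $2d$ in the $\kappa_i(T)$, with rational coefficients of height $O(\log q)$. After multiplication by a power of $T$ and by $\prod f_{j,b}^{2d}$, they become polynomials to which $(*)$ applies. Hence they vanish identically.

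By the recurrence, $W(T;U)$ is then a polynomial in $U$. Substituting $U_b=T^{\bm_b}$ shows that $R$ is a $q$-th power in $K(T)$, contrary to the hypothesis. This proves the claim.

\medskip
From now on $T$ is specialized to $t$, so $\psi_{jb},\Pi,\Psi\in K[U]$ and $W\in K[[U]]$. The {\em weight} of a monomial $U^\mu=\prod U_b^{\mu_b}$ is $w(\mu)=\sum\mu_b\cdot\bm_b$. Put $u=(t^{\bm_1},\ldots,t^{\bm_s})$. Then $u^\mu=t^{w(\mu)}$ and $\Psi(u)=\gamma^q$.

\medskip\noindent
{\em Step 2: Local estimates.}
Given numbers $\lambda_v\ge0$ and a power series $Y=\sum Y_\mu U^\mu$, consider the quantities $|Y_\mu|_ve^{-\lambda_vw(\mu)}$. Let $\|Y\|_v$ be their supremum if $v$ is finite, and their sum if $v$ is infinite. These norms are submultiplicative.

\begin{quote}
{\em Second Claim}: Let $\eta\in\{\delta,1\}$. Let $\chi_{jb}\in K[U_b]$ have $O(1)$ terms, no constant term, and coefficients of height $O(\eta M_bh_0)$. Put $Y=\prod(1+\chi_{jb})^{e_j/q}$. There are $\lambda_v\ge0$ with $\sum d_v\lambda_v=O(\eta h_0)$ such that
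\[
\begin{array}{lll}
e^{-\lambda_v}\le|q|_v\,,&\|Y\|_v\le1&\text{for finite }v,\\[2pt]
e^{-\lambda_v}\le1/(4q)\,,&\|Y-1\|_v\le1/(3q)&\text{for infinite }v.
\end{array}
\]
\end{quote}
Proof: Let $k'\ge1$ bound the total number of terms. Take the maximum of $M_b^{-1}\log^+|c|_v$ over all $j,b$ and all coefficients $c$ of $\chi_{jb}$. Define $\lambda_v$ by adding $-2\log|q|_v$ to this maximum if $v$ is finite, and $\log(4qk')$ if $v$ is infinite. The bound for $\sum d_v\lambda_v$ follows from (\ref{small}).

Every monomial of $\chi_{jb}$ has weight at least $M_b\ge1$. For finite $v$ we get $\|\chi_{jb}\|_v\le|q|_v^2$. Since $|\binom{e_j/q}m|_v\le|q|_v^{-2m}$, this gives $\|Y\|_v\le1$. For infinite $v$ we get $\sum\|\chi_{jb}\|_v\le1/(4q)$. Since $|\binom{e_j/q}m|\le1$, this gives $\|Y-1\|_v\le1/(4q-1)$. This proves the claim.

\medskip
Note that $\|Y^a\|_v\le2$ for infinite $v$ and $0\le a<q$. By (\ref{kappa}), the claim applies to $Y=W$ with $\eta=\delta$. We keep the symbols $\lambda_v$ and $\|\cdot\|_v$ for this case, so that
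\begin{equation}\label{lambda}
\sum_vd_v\lambda_v=O(\delta h_0)\,.
\end{equation}

Put $\tau_v=\log^+|1/t|_v$; then $\sum d_v\tau_v=h_0$. If $\tau_v>2\lambda_v$, the series $W(u)$ converges in $K_v$, and $\gamma=\xi W(u)$ with $\xi^q=1$. Let $S$ be the set of places where $\tau_v>2\lambda_v$ and $\xi=1$. Define $\sigma$ by
\[
\sum_{v\in S}d_v\tau_v=\sigma h_0\,.
\]

Suppose that $\tau_v>2\lambda_v$ and $\xi\ne1$. If $v$ is finite, then
\[
|W(u)-1|_v\le e^{\lambda_v-\tau_v}<e^{-\lambda_v}\le|q|_v\le|1-\xi|_v\,.
\]
If $v$ is infinite, then $|W(u)-1|_v\le1/(3q)$ and $|1-\xi|_v\ge4/q$. In both cases $|\gamma-1|_v\ge e^{-\lambda_v}$. So a place outside $S$ contributes at most $2d_v\lambda_v$ to $\lgcd(t,\gamma-1)$, and
\[
\lgcd(t,\gamma-1)\le(\sigma+O(\delta))h_0\,.
\]
As $N$ is large, it suffices to derive a contradiction from the assumption
\begin{equation}\label{sigma}
\sigma>\frac1A+\frac\ep2\,.
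\end{equation}

\medskip\noindent
{\em Step 3: The auxiliary function.}
Put $B=A(1-\ep/4)$. Since $A\ge2$, (\ref{sigma}) gives
\begin{equation}\label{gain}
B\sigma-1\ge\ep/2\,.
\end{equation}
Choose $\theta=\theta(k,A,\ep)>0$ with $(1+B\theta)^k\le1+\ep/8$. Let $D$ be a multiple of all the $M_b$, sufficiently large in terms of all the data, including $K$, $t$, $\gamma$ and the $n_i$.

We look for polynomials $P_0,\ldots,P_{A-1}\in K[U]$, not all zero, whose monomials have weights in $(D,(1+\theta)D]$, such that
\[
F=\sum_{a=0}^{A-1}P_aW^a
\]
has no monomial of weight $\le(1+B\theta)D$. Only the weights above $D$ impose conditions.

Let $r\le k$ be the number of variables. As $X\to\infty$, the number of monomials of weight at most $X$ is asymptotic to a positive multiple of $X^r$. So, as $D\to\infty$, the ratio of the number of equations to the number of unknowns tends to
\[
\frac{(1+B\theta)^r-1}{A((1+\theta)^r-1)}\le\frac BA(1+B\theta)^r<1-\frac\ep8\,.
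\]
The coefficients of the equations are coefficients of the $W^a$ of weight at most $D$. By (\ref{lambda}), each equation has height $O(\delta h_0D)$.

We use Siegel's lemma in the form of Bombieri and Vaaler \cite{BV}. It says that $m$ homogeneous linear equations over $K$, of height at most $L$, in $m'>m$ unknowns, have a nonzero solution over $K$ of height at most
\[
\frac m{m'-m}\Big(L+\frac12\log m'\Big)+\frac{\log|\mathrm{disc}\,K|}{2[K:\Q]}\,.
\]
Since $D$ is large, we obtain a solution $P=(P_a)$ with
\begin{equation}\label{hP}
h(P)=O(\delta h_0D)\,.
\end{equation}

\medskip\noindent
{\em Step 4: A zero of high order at $(u,\gamma)$.}
Introduce local variables $Z$ by $U=u(1+Z)$, componentwise, and give them the same weights as $U$. We have
\[
\frac{\psi_{jb}(u_b(1+Z_b))}{\psi_{jb}(u_b)}=1+\chi_{jb}\,,\qquad
\chi_{jb}=\sum_{i\in I_{jb}}\frac{c_it^{n_i}}{f_{j,b}(t)}\big((1+Z_b)^{\ba_i}-1\big)\,.
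\]
The coefficients of $\chi_{jb}$ have height $O(M_bh_0)$, because no exponent from a later class occurs in them. This is the purpose of Step 1. Apply the Second Claim with $\eta=1$ to $Y=\prod(1+\chi_{jb})^{e_j/q}$, and call the resulting numbers $\lambda_v'$. Then $\sum d_v\lambda_v'=O(h_0)$. Put
\[
\widetilde W=\gamma Y\,,\qquad\widetilde F=\sum_aP_a(u(1+Z))\,\widetilde W^a\in K[[Z]]\,.
\]
Thus $\widetilde W$ is the $q$-th root of $\Psi(u(1+Z))$ with constant term $\gamma$.

Let $\beta Z^\nu$ be a nonzero term of $\widetilde F$. We estimate $\beta$ at every place. At infinite places, the numbers of monomials and the binomial coefficients contribute factors $e^{O(D)}$. These are absorbed in $e^{O(\lambda_vD)}$, since $\lambda_v\ge1$ there.

For $v\notin S$ we use only that the weights in the $P_a$ lie between $D$ and $(1+\theta)D$. This gives
\begin{align*}
\log|\beta|_v\le{}&\log|P|_v-D\tau_v+(1+\theta)D\log^+|t|_v\\
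&+\lambda_v'w(\nu)+A\log^+|\gamma|_v+O(\lambda_vD)\,.
\end{align*}

For $v\in S$ the series $W(u(1+Z))$ converges near $Z=0$ and has constant term $\gamma$, so it equals $\widetilde W$. Hence $\widetilde F=F(u(1+Z))$ over $K_v$, and
\[
\beta=\sum_{w(\mu)>(1+B\theta)D}F_\mu\binom\mu\nu t^{w(\mu)}\,.
\]
Here $|\binom\mu\nu|_v\le e^{\lambda_vw(\mu)}$. Therefore $|\beta|_v\le\|F\|_v\,e^{-(\tau_v-2\lambda_v)(1+B\theta)D}$, and
\[
\log|\beta|_v\le\log|P|_v-(1+B\theta)D\tau_v+O(\lambda_vD)\,.
\]

Multiply these inequalities by $d_v$ and add them. The term $Ah(\gamma)$ is at most $D$, since $D$ is large. The product formula, together with (\ref{lambda}) and (\ref{hP}), gives
\[
0\le\theta(1-B\sigma)Dh_0+O(w(\nu)h_0)+O(\delta Dh_0)\,.
\]
By (\ref{gain}), and because $N$ is large, there is an effective $\rho\in(0,1)$, depending only on $k,A,\ep,\Lambda$, such that
\begin{equation}\label{order}
\text{every monomial of }\widetilde F\text{ has weight greater than }\rho D\,.
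\end{equation}

\medskip\noindent
{\em Step 5: Such a zero is impossible.}
We first eliminate $W$ by means of a Wronskian. By the First Claim, some irreducible $\pi\in\Qb[U]$ divides $\Psi$ with a multiplicity $e$ prime to $q$. Let $\partial$ be the derivative with respect to a variable that occurs in $\pi$, and put $\mathcal D=q\Pi\partial$. Then $\mathcal DW/W$ is a polynomial. Let $\mathcal A=\{a:P_a\ne0\}$, and define polynomials $P_{ia}$ and $\Delta$ by
\[
\mathcal D^i(P_aW^a)=P_{ia}W^a\,,\qquad\Delta=\det(P_{ia})_{0\le i<\#\mathcal A,\ a\in\mathcal A}\,.
\]

We check that $\Delta\ne0$. Extend the valuation $\mathrm{ord}_\pi$ to the field $\Qb(U,W)$. The constants of $\mathcal D$ in this field are algebraic over the field generated by the other variables, so the nonzero constants have valuation $0$. The valuation of $P_aW^a$ is congruent to $ae/q$ modulo $\Z$, and these classes are distinct because $A\le q$. Hence the $P_aW^a$ with $a\in\mathcal A$ are linearly independent over the constants. Their Wronskian $\Delta\prod_{a\in\mathcal A}W^a$ is therefore nonzero.

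The coefficients of the operators used here do not depend on $D$. So, for large $D$, all monomials of $\Delta$ have weight at most $3AD$, and
\[
h(\Delta)\le A\,h(P)+D=O(\delta h_0D)\,.
\]

The series $\widetilde W$ satisfies the same differential equation as $W$. Thus $\mathcal D^i\widetilde F=\sum_aP_{ia}(u(1+Z))\widetilde W^a$. Since $\widetilde W$ is a unit of $K[[Z]]$, Cramer's rule shows that $\Delta(u(1+Z))$ lies in the ideal generated by the $\mathcal D^i\widetilde F$ with $i<A$. By (\ref{order}), all its monomials $Z^\nu$ satisfy $w(\nu)>\rho D/2$ when $D$ is large.

Put $D_b=3AD/M_b$. By Lemma \ref{lem scales}(a), $\Delta$ has degree at most $D_b$ in $U_b$, and the exponents $\nu$ just considered satisfy
\[
\sum_b\frac{|\nu_b|}{D_b}\ge\frac{w(\nu)}{3A\Lambda D}>\frac\rho{6A\Lambda}\,.
\]
By Lemma \ref{lem scales}(c) we have $D_b/D_{b+1}\ge N^2$. Since $N$ and $D$ are large, Lemma \ref{lem product} applies, with $c=c(k,\rho/(6A\Lambda))=O(1)$. It gives an index $b$ and a nonzero polynomial $Q$ with
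\[
Q(t^{\bm_b})=0\,,\qquad\deg Q\le c\,,\qquad h(Q)=O(\delta M_bh_0)\,.
\]

We may assume that $\Omega(\Lambda)\ge2c$. By Lemma \ref{lem scales}(d), distinct monomials of $Q$ then give exponents in $Q(T^{\bm_b})$ that differ by at least $M_b/N$. Lemma \ref{lem gap} yields
\[
\frac{M_bh_0}N\le h(Q)+O(1)=O\Big(\frac{M_bh_0}{N^2}\Big)\,.
\]
This is false, since $N$ is large. So (\ref{sigma}) cannot hold, and (i) is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th main}(ii)]
Let $\xi$ run through the $q$-th roots of unity. Apply (i) to each $\xi\gamma$, with $A=q$ and with $\ep/q$ in place of $\ep$. We obtain
\begin{equation}\label{branches}
\lgcd(t,\xi\gamma-1)\le\frac{1+\ep}q\,h(t)\,.
\end{equation}
The case $\xi=1$ gives the required upper bound.

For the lower bound, let $e^{L_v}$ be the maximum (for finite $v$) or the sum (for infinite $v$) of the absolute values of the coefficients of $R$. Then $L_v\ge0$ and $\sum d_vL_v\le qk\log(2H)$. If $|t|_v<1$, we have
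\[
\prod_\xi|\xi\gamma-1|_v=|R(t)-1|_v\le e^{L_v-\tau_v}\,,
\]
where $\tau_v=\log^+|1/t|_v$ as before. It follows that, at every place,
\[
\sum_\xi\min\big(\tau_v,\ \log^+|\xi\gamma-1|_v^{-1}\big)\ge\tau_v-L_v\,.
\]
Hence $\sum_\xi\lgcd(t,\xi\gamma-1)\ge h(t)-qk\log(2H)$. Subtract (\ref{branches}) for the $q-1$ roots $\xi\ne1$. This gives $\lgcd(t,\gamma-1)\ge(1/q-\ep)h(t)$ as soon as $h(t)\ge q^2k\ep^{-1}\log(2H)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ab} M.~Abouzaid, Heights and logarithmic gcd on algebraic curves, {\em Int. J. Number Theory} {\bf 4} (2008), 177--197.
\bibitem{AMZ} F.~Amoroso, D.~Masser, U.~Zannier, Bounded height in pencils of finitely generated subgroups, {\em Duke Math. J.} {\bf 166} (2017), 2599--2642.
\bibitem{BW} A.~Baker, G.~W\"ustholz, Logarithmic forms and group varieties, {\em J. Reine Angew. Math.} {\bf 442} (1993), 19--62.
\bibitem{Be} M.A.~Bennett, Rational approximation to algebraic numbers of small height: the Diophantine equation $|ax^n-by^n|=1$, {\em J. Reine Angew. Math.} {\bf 535} (2001), 1--49.
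\bibitem{BL} M.A.~Bennett, A.~Levin, The Nagell--Ljunggren equation via Runge's method, {\em Monatsh. Math.} {\bf 177} (2015), 15--31.
\bibitem{Beu} F.~Beukers, On the generalized Ramanujan--Nagell equation I, {\em Acta Arith.} {\bf 38} (1981), 389--410.
\bibitem{Bo} E.~Bombieri, On Weil's ``th\'eor\`eme de d\'ecomposition'', {\em Amer. J. Math.} {\bf 105} (1983), 295--308.
\bibitem{BV} E.~Bombieri, J.~Vaaler, On Siegel's lemma, {\em Invent. Math.} {\bf 73} (1983), 11--32.
\bibitem{BGS} J.-B.~Bost, H.~Gillet, C.~Soul\'e, Heights of projective varieties and positive Green forms, {\em J. Amer. Math. Soc.} {\bf 7} (1994), 903--1027.
\bibitem{BM} Y.~Bugeaud, M.~Mignotte, L'\'equation de Nagell--Ljunggren $\frac{x^n-1}{x-1}=y^q$, {\em Enseign. Math.} {\bf 48} (2002), 147--168.
\bibitem{BMR} Y.~Bugeaud, M.~Mignotte, Y.~Roy, On the Diophantine equation $\frac{x^n-1}{x-1}=y^q$, {\em Pacific J. Math.} {\bf 193} (2000), 257--268.
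\bibitem{BMRS} Y.~Bugeaud, M.~Mignotte, Y.~Roy, T.N.~Shorey, The equation $\frac{x^n-1}{x-1}=y^q$ has no solution with $x$ square, {\em Math. Proc. Cambridge Philos. Soc.} {\bf 127} (1999), 353--372.
\bibitem{CKV} P.-J.~Cazorla Garc\'ia, A.~Koutsianas, L.~Villagra-Torcomian, The generalized Fermat equation $Ax^2+By^r=Cz^p$ and applications, arXiv:2605.02632.
\bibitem{CZ} P.~Corvaja, U.~Zannier, Finiteness of odd perfect powers with four nonzero binary digits, {\em Ann. Inst. Fourier} {\bf 63} (2013), 715--731.
\bibitem{DG} H.~Darmon, A.~Granville, On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$, {\em Bull. London Math. Soc.} {\bf 27} (1995), 513--543.
\bibitem{Ev} J.-H.~Evertse, An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma, {\em Acta Arith.} {\bf 73} (1995), 215--248.
\bibitem{Fo} K.~Ford, The distribution of integers with a divisor in a given interval, {\em Ann. of Math.} {\bf 168} (2008), 367--433.
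\bibitem{Ha} P.~Habegger, Quasi-equivalence of heights and Runge's theorem, arXiv:1608.04206.
\bibitem{HKM} N.~Hirata-Kohno, T.~Kov\'acs, T.~Miyazaki, On the Nagell--Ljunggren equation, {\em RIMS K\^oky\^uroku}, no.~2013.
\bibitem{HS} N.~Hirata-Kohno, T.N.~Shorey, On the equation $(x^m-1)/(x-1)=y^q$ with $x$ power, in {\em Analytic Number Theory (Kyoto, 1996)}, Cambridge Univ. Press, 1997, 119--125.
\bibitem{LMT} A.~Laradji, M.~Mignotte, N.~Tzanakis, On $px^2+q^{2n}=y^p$ and related Diophantine equations, {\em J. Number Theory} {\bf 131} (2011), 1575--1596.
\bibitem{Le} H.W.~Lenstra, Finding small degree factors of lacunary polynomials, in {\em Number Theory in Progress}, vol.~1, de Gruyter, 1999, 267--276.
\bibitem{Lo} D.~Lombardo, Interpolation determinants and the Lebesgue--Nagell equation $a^2-D=b^p$, arXiv:2609.23899.
\bibitem{ST} T.N.~Shorey, R.~Tijdeman, {\em Exponential Diophantine Equations}, Cambridge Univ. Press, 1986.
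\bibitem{Sp} V.G.~Sprind\v zuk, Arithmetic specializations in polynomials, {\em J. Reine Angew. Math.} {\bf 340} (1983), 26--52.
\bibitem{Za} U.~Zannier, On composite lacunary polynomials and the proof of a conjecture of Schinzel, {\em Invent. Math.} {\bf 174} (2008), 127--138.
\end{thebibliography}
\end{document}
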